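\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{question}[lemma]{Question}
\theoremstyle{remark}
\newtheorem{remarks}[lemma]{Remarks}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}\newcommand{\F}{\mathbb F}\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathbb H}\newcommand{\OO}{\mathcal O}
\newcommand{\calF}{\mathcal F}\newcommand{\calJ}{\mathcal J}
\newcommand{\Qbar}{\overline{\Q}}\newcommand{\Sbar}{\overline S}
\newcommand{\eps}{\varepsilon}
\newcommand{\pair}[1]{\langle #1\rangle}
\DeclareMathOperator{\Br}{Br}\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\PGL}{PGL}
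\DeclareMathOperator{\PSL}{PSL}\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\vol}{\widehat{vol}}
\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\disc}{disc}

\title[Prime divisors of Brauer groups of K3 surfaces]{A uniform bound for the number of primes dividing the Brauer group of a K3 surface of Picard rank $19$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $S$ be a K3 surface of geometric Picard rank $19$, or a principal homogeneous space of an abelian surface of geometric Picard rank $3$, over a number field of degree $d$. We prove that the number of primes dividing $\#(\Br S/\Br_1S)$ is bounded in terms of $d$ and the discriminant of the geometric N\'eron--Severi lattice. We also prove that if a non-CM elliptic curve over a number field of degree $d$ has abelian $n$-division field, then the number of prime factors of $n$ is bounded in terms of $d$. Both results are unconditional. They follow from a polynomial height bound for points of bounded degree on modular and Shimura curves with split or non-split Cartan structure at many primes, which we obtain by using Heegner points as the auxiliary points in Vojta's method.
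\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a number field with absolute Galois group $\Gamma_F$, and let $S/F$ be a K3 surface or a principal homogeneous space of an abelian surface. By a theorem of Skorobogatov and Zarhin \cite{SZ08}, the group $(\Br\Sbar)^{\Gamma_F}$ is finite. It contains the transcendental Brauer group $\Br S/\Br_1S$. V\'arilly-Alvarado and Viray asked for an analogue of Merel's theorem in this setting.

\begin{question}[{\cite[Question 1.1]{VAV}}]\label{q}
Is $\#(\Br S/\Br_1S)$ bounded in terms of $[F:\Q]$ and the lattice $\NS\Sbar$?
\end{question}

The first case with moduli is that of K3 surfaces of Picard rank $19$ and abelian surfaces of Picard rank $3$. Here the $\ell$-primary part is known to be bounded for each fixed prime $\ell$ \cite{VAV,CC}. This controls any finite set of primes chosen in advance, but says nothing about the others. Our main theorem concerns all primes at once.

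\begin{theorem}\label{thm:Br}
For all positive integers $d$ and $\Delta$ there is a constant $C(d,\Delta)$ with the following property. Let $F$ be a number field of degree at most $d$. Let $S/F$ be a K3 surface of geometric Picard rank $19$, or a principal homogeneous space of an abelian surface of geometric Picard rank $3$, with $|\disc\NS\Sbar|=\Delta$. Then at most $C(d,\Delta)$ primes divide $\#(\Br\Sbar)^{\Gamma_F}$.
\end{theorem}

For products of isogenous elliptic curves and their Kummer surfaces, Question~\ref{q} amounts to bounding the level of an abelian division field of a non-CM elliptic curve \cite[\S6]{VAV}. The corresponding statement is as follows.

\begin{theorem}\label{thm:EC}
For every positive integer $d$ there is a constant $C(d)$ with the following property. If $E$ is a non-CM elliptic curve over a number field $F$ of degree at most $d$, and $F(E_n)/F$ is abelian, then at most $C(d)$ primes divide $n$.
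\end{theorem}

Both theorems come from a statement about Shimura curves. Let $D\geq1$ be the discriminant of an indefinite quaternion algebra over $\Q$, and let $N$ be squarefree and prime to $6D$. For each $p\mid N$ choose a Cartan subgroup $T_p\subset\PGL_2(\F_p)$, split or non-split. Let $X^D(T)$ be the Shimura curve with this level structure (see \S\ref{sec:Cartan}). The curves $X^1(T)$ include $X_{s}(N)$ and $X_{ns}(N)$.

\begin{theorem}\label{thm:points}
For all $d$ and $D$ there is a constant $C(d,D)$ such that, if $N$ has more than $C(d,D)$ prime factors, then every point of degree at most $d$ on $X^D(T)$ is a cusp or a CM point.
\end{theorem}

\begin{remarks}\hfill
\begin{enumerate}
\item[(i)] For K3 surfaces, $\#(\Br_1S/\Br_0S)$ is absolutely bounded \cite[\S6.1]{VAV}. Hence Theorem~\ref{thm:Br} also holds for $\Br S/\Br_0S$. It covers every lattice of rank $19$, including those whose moduli spaces are compact.
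\item[(ii)] We do not answer Question~\ref{q}. We bound the number of distinct primes, and not their size. The method needs many primes, and gives no information on $X_{ns}(p)$ for a single prime $p$.
\end{enumerate}
\end{remarks}

\subsection{Earlier work}
The $\ell$-primary bounds of \cite{VAV} were extended to all one-parameter families by Cadoret and Charles \cite{CC}; see also \cite{BBV}. Orr and Skorobogatov answered Question~\ref{q} for surfaces of CM type, which include those of maximal Picard rank \cite{OS}.

The main difficulty in rank $19$ is the non-split Cartan case of Serre's uniformity question. Over a fixed number field containing no Hilbert class field of an imaginary quadratic field, one can use isogeny characters \cite{LV,Kim}. These arguments do not distinguish CM points from other points, and in bounded degree CM points cannot be avoided. For example, $X_{ns}(N)$ has quadratic CM points whenever all primes dividing $N$ are inert in $\Q(\sqrt{-7})$.

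Turcas \cite{Tur} has deduced Serre's uniformity in bounded degree from the Bombieri--Lang conjecture. He also reports an announcement by Alp\"oge, of December 2026, of proofs of Vojta's conjecture and of Serre's uniformity, whose accompanying archive omits the proofs. The announced bound would supersede Theorem~\ref{thm:EC}. Nothing below depends on it.

\subsection{The method}
As in the work of Bilu and Parent \cite{BP}, we bound the height of a point from above and compare with an isogeny estimate. Let $P$ be a point of bounded degree and large height $H$. Vojta's method \cite{Voj} shows that two points of very different large heights cannot point in nearly the same direction in a Mordell--Weil group. It bounds $H$ only if one is given a suitable second point, an anchor in the terminology of Bombieri \cite{Bom82}.

We take a Heegner point $y$ as the anchor. By Gross--Zagier and Kolyvagin--Logachev, the Mordell--Weil group has rank one in each Hecke eigenspace where the trace of $y$ is nonzero. So a real combination of Hecke operators turns $P$ towards $y$. The height of $y$ is only about $\log N$, and we therefore need a form of Vojta's inequality whose error term is also $O(\log N)$. Even then, a single pair $(P,y)$ falls short by a constant factor. If $N$ has $k$ prime factors, the normalizers of the $T_p$ produce $2^k$ such pairs, and their contributions add up. This use of a group is borrowed from Bombieri's equivariant Thue--Siegel principle \cite{Bom93}.

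Several related ideas appear in the literature. Dogra and Le Fourn \cite{DLF} use rank one quotients of Cartan Jacobians for quadratic Chabauty. Garcia-Fritz and Pasten \cite{GFP} obtain height bounds from automorphisms and Mumford's gap principle. Yu, Yuan and Zhou \cite{YYZ} prove an explicit Vojta inequality using canonical adelic metrics. Heights of Heegner points in the level aspect were studied by Michel and Ullmo \cite{MU}.

\subsection{Outline}
In \S\ref{sec:ineq} we prove the height inequality for an arbitrary product of two curves. In \S\ref{sec:Cartan} we compare $X^D(T)$ with a modular curve that carries Heegner points, and we classify its correspondences of small degree. In \S\ref{sec:CM} we estimate the heights of the Heegner points and the error term of the inequality. The height bound and the theorems above are proved in \S\ref{sec:main}.

\subsection{Background and notation}\label{ss:notation}
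Curves called $X$ or $Y$ are smooth, projective and geometrically connected over $\Q$. Heights are absolute and logarithmic, and $n_v$ denotes the usual weight $[F_v:\Q_v]/[F:\Q]$ of a place $v$ of a sufficiently large number field. We write $J_X$ for the Jacobian of $X$, and $\pair{\ ,\ }$ and $|\ |$ for the N\'eron--Tate pairing and norm. They are normalized so that $|\ |^2$ is minus the arithmetic self-intersection. Homomorphisms of Jacobians are defined over $\Q$ unless stated otherwise. For $t\in\Hom(J_X,J_Y)\otimes\R$ we let $t^\dagger$ be the adjoint and put $\|t\|^2:=\tr(t^\dagger t)$, with traces taken on $H_1$.

We use adelic line bundles as in \cite{YZ}, written additively. The height of a point $x$ with respect to $L$ is $L(x)$, and $L+c$ is $L$ with its archimedean metric scaled so that heights increase by $c$. The \emph{class} of $L$ is its numerical class on the generic fibre.

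Each of our curves $X$ comes with a finite map $\varphi\colon X\to\PP^1$, of degree $m_X$. Put $h(x):=h(\varphi(x))$ and $\xi_X:=m_X^{-1}\varphi^*\OO(1)$, where $\OO(1)$ has the metrics defining the Weil height. Thus $\xi_X$ is nef of degree $1$, and $\xi_X^2=0$. Put $[x]:=x-\xi_X\in J_X(\Qbar)\otimes\R$. Pulling back canonical metrics from Jacobians gives the following adelic $\R$-line bundles.
\begin{itemize}
\item For symmetric semipositive $s\in\End(J_X)\otimes\R$, the nef bundle $\Theta_s$ on $X$ has height function $\pair{s[x],[x]}$ and degree $\tr s$. We set $\kappa(s):=\xi_X\cdot\Theta_s$.
\item For $t\in\Hom(J_X,J_Y)\otimes\R$, the bundle $\Pi_t$ on $X\times Y$ has height function $\pair{t[x],[y]}$. It is flat on the fibres of both projections. Its Deligne pairings along $X$ with itself and with $\xi_X$ are $-\Theta_{tt^\dagger}$ and $0$, and similarly along $Y$.
\end{itemize}
At a finite place the curvature of $\Theta_s$ is supported on the minimal skeleton of the Berkovich curve \cite{Zha}, so it gives no mass to open discs.

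\section{A height inequality on a product of two curves}\label{sec:ineq}

In this section $X$ and $Y$ have positive genus, and their maps to $\PP^1$ are unramified outside a finite set $\Sigma\ni\infty$. Implied constants depend only on $\Sigma$, except in \S\ref{ss:proofineq}.

Let $x\in X(\Qbar)$ with $\varphi(x)\notin\Sigma$. A \emph{system of discs} at $x$ is a family of radii $r_v\leq1$, almost all equal to $1$, such that $\varphi$ splits completely over the open disc with centre $\varphi(x)$ and radius $r_v$ in $\C_v$. At archimedean places we require this for the radius $2r_v$. The function $z=\varphi-\varphi(x)$ then identifies a neighbourhood of $x$ with the disc $|z|_v<r_v$. The \emph{cost} of the system is
\[ c(x):=-\sum_v n_v\log r_v. \]

\begin{theorem}\label{thm:ineq}
Let $0\neq t\in\Hom(J_X,J_Y)\otimes\R$. Let $x_1,\dots,x_r\in X(\Qbar)$ be distinct, let $y_1,\dots,y_r\in Y(\Qbar)$, and fix systems of discs at all these points. Let $a,b,\alpha,\beta>0$ be such that the class of $(a-r\alpha)\xi_X+(b-\beta)\xi_Y-\Pi_t$ is nef. Then
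\begin{multline*}
\sum_{i=1}^r\Big(\pair{t[x_i],[y_i]}-a\frac{h(x_i)+1}{m_X}-b\frac{h(y_i)+1}{m_Y}-\frac{\alpha c(x_i)+\beta c(y_i)}3\Big)\\
\leq\frac{b\,\kappa(tt^\dagger)+a\,\kappa(t^\dagger t)+\Pi_t^3/3}{\alpha\beta}.
\end{multline*}
\end{theorem}

The right side does not depend on $r$. In \S\S\ref{ss:discs}--\ref{ss:nef} we give the estimates needed to apply the theorem. Its proof occupies \S\S\ref{ss:vol}--\ref{ss:proofineq}.

\subsection{Discs and N\'eron--Tate heights}\label{ss:discs}
Let $\mu_{x,v}$ be the uniform probability measure on the boundary of the disc at $x$. At a finite place it is a point mass on the Berkovich curve. For a divisor $A=\sum a_xx$ of degree $0$, let $E_v(A)\geq0$ be the Dirichlet energy of the potential of $\sum a_x\mu_{x,v}$. This is a quadratic form in $A$. It is normalized so that a unit current across an annulus with radii $r<R$ has energy $\log(R/r)$. At a finite place, $E_v(x-x')$ is the effective resistance between the two boundary points, so it is at most the length of any path joining them.

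\begin{lemma}\label{lem:energy}
If the discs at the points of $A$ are pairwise disjoint, then
\[ |A|^2=\sum_xa_x^2c(x)-\sum_vn_vE_v(A). \]
\end{lemma}

\begin{proof}
Let $G_v$ be a N\'eron function for $A$. On the disc at $x$ it is $-a_x\log|z|_v$ plus a harmonic function, whose value at $x$ we call $\gamma_{x,v}$. The decomposition of the height into local symbols, with the local parameters $z$, reads $|A|^2=-\sum_vn_v\sum_xa_x\gamma_{x,v}$ \cite{Gro}. Subtracting $a_x\log^+(r_v/|z|_v)$ from $G_v$ on each disc gives the potential of $\sum a_x\mu_{x,v}$. Hence $E_v(A)=\sum_xa_x(\gamma_{x,v}-a_x\log r_v)$.
\end{proof}

\begin{lemma}\label{lem:poly}
Let $x\in X(\Qbar)$ with $\varphi(x)\notin\Sigma$, and let $s$ and $t$ be as in \S\ref{ss:notation}.
\begin{enumerate}
\item There is a system of discs at $x$ with $c(x)\ll h(x)+m_X$.
\item We have $\kappa(s)\ll m_X\|s\|$ and $|\Pi_t^3|\ll(m_Xm_Y(1+\|t\|))^{O(1)}$.
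\item We have $\big|\pair{s[x],[x]}-\tr(s)h(x)/m_X\big|\ll(m_X(1+\|s\|))^{O(1)}(1+h(x))^{1/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $R_v$ be the minimum of $1$ and the distance from $\varphi(x)$ to $\Sigma\setminus\{\infty\}$. Then $-\sum n_v\log R_v\ll h(x)+1$. At archimedean places take $r_v=R_v/2$. By the theorem of Dwork and Robba \cite{DR} (see \cite[\S4]{BB}), an \'etale cover of degree $m$ of an open $\ell$-adic disc of radius $R$ splits over the concentric disc of radius $R$ if $\ell>m$, and over that of radius $R/(\ell m)$ in any case. Since $\sum_{\ell\leq m}\log(\ell m)\ll m$, this proves (1).

(2) The point $[x]$ is represented by $x$ minus the average of its fibre, so Lemma~\ref{lem:energy} gives $|[x]|^2\leq c(x)$. By the equidistribution of roots of unity, $\kappa(s)$ is a limit of averages of $\pair{s[x],[x]}$ over points with $h(x)=0$. This gives the first bound.

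Let $L_\pm$ be the nef bundles with height functions $|t[x]\pm[y]|^2$. Then $4\Pi_t=L_+-L_-$, so $|(4\Pi_t)^3|\leq(L_++L_-)^3$. Now $L_++L_-$ is twice the sum of the pullbacks of $\Theta_{t^\dagger t}$ from $X$ and $\Theta_1$ from $Y$. The Hodge index theorem, applied to $\Theta_s-\tr(s)\xi$, gives $\Theta_s^2\leq2\tr(s)\kappa(s)$. As the genera are $O(m_X)$ and $O(m_Y)$, the second bound follows.

(3) Let $\bar x$ be the divisor $x$ with the Green functions $g_v=\log^+(r_v/|z|_v)$, extended by zero outside the discs of (1). Then $\bar x^2=-c(x)$, and $\bar x\cdot L=L(x)+\sum n_v\int g_v\,c_1(L)_v$ for every $L$. For $L=\xi_X$ and $L=\Theta_s$ the integrals vanish at finite places. At archimedean places they are $O(1/m_X)$ and $O(\|s\|)$ respectively, the latter because the Bergman form of $X$ is bounded by that of the disc of radius $2r_v$.

Put $M=\Theta_s-\tr(s)\xi_X$ and $M'=\bar x-\xi_X$. Both have degree $0$. We have $-M^2\leq2\tr(s)\kappa(s)$ and $-M'^2\ll h(x)+m_X$, while
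\[ M\cdot M'=M(x)-\kappa(s)+O(\|s\|+\tr s). \]
The Hodge index inequality $(M\cdot M')^2\leq M^2M'^2$ gives (3).
\end{proof}

\subsection{Nef classes}\label{ss:nef}
Let $Z\subset X\times Y$ be a reduced curve over $\Q$ containing no fibre. Let $d_X$ and $d_Y$ be its degrees over the two factors, and let $u_Z\colon J_X\to J_Y$ be the induced map. Its class is that of $d_Y\xi_X+d_X\xi_Y-\Pi_{u_Z}$, and $\Pi_t\cdot Z=\tr(t^\dagger u_Z)$. The following argument is Vojta's. Here $g_Y$ is the genus of $Y$.

\begin{lemma}\label{lem:nef}
We have $\|u_Z\|^2\leq2d_Y(d_X+g_Y)$. The class of $a\xi_X+b\xi_Y-\Pi_t$ is nef if $a,b>0$, $ab\geq\|t\|^2$ and $b^2\geq8g_Y\|t\|^2$.
\end{lemma}

\begin{proof}
Apply adjunction to each geometric component of $Z$, and the Hurwitz formula to its projection to $X$. Distinct components meet non-negatively, so $Z^2\geq-2g_Yd_Y$. Since $Z^2=2d_Xd_Y-\|u_Z\|^2$, the first claim follows. For the second,
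\[ \Pi_t\cdot Z\leq\|t\|\sqrt{2d_Xd_Y}+\|t\|\sqrt{2g_Yd_Y}\leq(ad_X+\tfrac12bd_Y)+\tfrac12bd_Y, \]
and the fibres have degrees $a$ and $b$.
\end{proof}

\subsection{A lower bound for arithmetic volumes}\label{ss:vol}
We use three known results.
\begin{enumerate}
\item[(V1)] If $A$ and $B$ are nef adelic line bundles on a projective surface over $\Q$, then $\vol(A-B)\geq A^3-3A^2B$ \cite{Yua,YZ}.
\item[(V2)] If $L$ is big, there are nef $A'$ on birational models with $L-A'$ effective and $A'^3$ arbitrarily close to $\vol(L)$ \cite{Che,YZ}.
\item[(V3)] Let $B$ be nef of positive degree on $Y$, and let $M_1,\dots,M_n$ be integrable adelic line bundles on $Y$. There is a sequence of distinct points $y\in Y(\Qbar)$ along which $M_i(y)\to M_i\cdot B/\deg B$ for every $i$. This is the main theorem of \cite{Sza}, applied to the functional $M\mapsto M\cdot B/\deg B$.
\end{enumerate}
The loss in (V1) is too large for us. It can be removed when $B$ comes from a curve.

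\begin{lemma}\label{lem:vol}
Let $A$ be a nef adelic $\Q$-line bundle on $X\times Y$, and let $B$ be one on $Y$, of positive degree. For $c>B^2/\deg B$ we have $\vol(A-B+c)\geq(A-B+c)^3$.
\end{lemma}

\begin{proof}
For rational $u\in[0,1]$ put $L_u=A-uB+c$. If $B(y)\leq c$, the restriction of $L_u$ to $X\times\{y\}$ is nef. Its self-intersection is the height of $y$ for the Deligne pairing of $L_u$ with itself. Applying (V3) to this pairing and to $B$ gives $L_u^2B\geq0$.

Let $A'$ be nef on a birational model, with $L_u-A'$ effective. For almost all $y$ with $B(y)\leq c$, the restrictions of $L_u$ and $A'$ to the fibre are nef with effective difference, so the first has the larger self-intersection. Applying (V3) to both Deligne pairings and to $B$ gives $A'^2B\leq L_u^2B$. By (V1) and (V2), for rational $\delta>0$,
\[ \vol(L_u-\delta B)\geq\vol(L_u)-3\delta L_u^2B. \]
This also holds if $L_u$ is not big, since the right side is then at most $0$. Summing over fine subdivisions of $[0,1]$ yields $\vol(L_1)\geq L_0^3-3\int_0^1L_u^2B\,du=L_1^3$.
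\end{proof}

\subsection{Proof of Theorem~\ref{thm:ineq}}\label{ss:proofineq}
We use the slope method \cite{Bos}. By continuity, after increasing $a$ and $b$ slightly, we may assume that the class in the hypothesis is ample, that $t,a,b$ are rational, and that $\alpha/\beta$ is irrational. Put $L_0=a\xi_X+b\xi_Y-\Pi_t$. By \S\ref{ss:notation},
\begin{equation}\label{eq:L3}
L_0^3=-3b\,\kappa(tt^\dagger)-3a\,\kappa(t^\dagger t)-\Pi_t^3.
\end{equation}
For a small rational $\eta>0$ let $L=L_0+\eta\Theta_1$, with $\Theta_1$ taken on $X$. The bundle $\eta\Theta_1-\Pi_t+\Theta_{tt^\dagger}/4\eta$ is nef, being the canonical bundle with height function $\eta\,|[x]-t^\dagger[y]/2\eta|^2$. Hence Lemma~\ref{lem:vol} gives, for all large $c$,
\begin{equation}\label{eq:lower}
\vol(L+c)\geq L^3+3cV,
\end{equation}
where $V$ is the self-intersection of the class of $L$. Below, $O(\eta)$ may depend on all the data except $c$.

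Let $\mathcal E_n=H^0(X\times Y,nL)$, for large divisible $n$, with the supremum norms of $n(L+c)$. It has rank $(V/2+o(1))n^2$. Consider the Taylor coefficients of a section at the points $(x_i,y_i)$, in the coordinates $z,z'$ of the discs, with exponents in the triangle
\[ \mathcal T_n=\{(e,e')\in\Z_{\geq0}^2: e/\alpha+e'/\beta<n\}. \]
These coefficients can be prescribed arbitrarily. Indeed, the class of $L-r\alpha\xi_X$ is ample, so by Serre vanishing $\mathcal E_n$ surjects onto the sections over the union of the fibres $\{x_i\}\times Y$, each taken with multiplicity at least $n\alpha$. On such a thickened fibre, $nL$ is an iterated extension of line bundles on $Y$ of degree $nb$. Since $b>\beta$, the expansion at $y_i$ up to order $n\beta$ is arbitrary.

Let $\mathcal K_n\subset\mathcal E_n$ be the subspace, defined over a number field, where all these coefficients vanish. If $\zeta,\zeta'$ are roots of unity, the mean of $L_0$ over the points above $(\zeta,\zeta')$ is $0$. So the points where $L\leq O(\eta)$ are Zariski dense. Evaluating sections at such points and using Minkowski's theorem, we see that every subspace of $\mathcal K_n$ has slope at most $n(c+O(\eta)+o(1))$.

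Filter $\mathcal E_n/\mathcal K_n$ by treating the points one after another, and at each point ordering the exponents by $e/\alpha+e'/\beta$. Each graded piece maps isomorphically to the fibre of $nL$ at some $(x_i,y_i)$, by taking the coefficient of the leading monomial $z^ez'^{e'}$. We bound the norms of this map.

At a finite place, the metric of $L$ is constant in a trivialization on any smaller closed polydisc, because its weight is harmonic in each variable. So the norm is at most $r_v^{-e}r_v'^{-e'}$. At an archimedean place, the leading monomial is a vertex of the Newton polygon. By Jensen's inequality, the logarithm of its size on the torus $|z|=r_v$, $|z'|=r'_v$ is at most the mean of the logarithm of the whole series. The norm is therefore at most $r_v^{-e}r_v'^{-e'}\exp(n\delta)$, where $\delta$ is the mean of the weight of $L$ on the torus minus its value at the centre. The weight of $\Pi_t$ is harmonic in each variable and contributes nothing, so $\delta\leq a/m_X+b/m_Y+O(\eta)$. Thus the graded piece has degree at most
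\[ n\big(c+L_0(x_i,y_i)+a/m_X+b/m_Y+O(\eta)\big)+e\,c(x_i)+e'c(y_i). \]

For large $c$ all these bounds are positive. Their sum, including the contribution of $\mathcal K_n$, then bounds the degree of every subspace of $\mathcal E_n$. The largest such degree is $\vol(L+c)n^3/6+o(n^3)$ \cite{Che}. The triangle has area $\alpha\beta n^2/2$ and barycentre $(n\alpha/3,n\beta/3)$, so
\[ \frac{\vol(L+c)}6\leq\frac{cV}2+O(\eta)+\frac{\alpha\beta}2\sum_i\Big(L_0(x_i,y_i)+\frac a{m_X}+\frac b{m_Y}+\frac{\alpha c(x_i)+\beta c(y_i)}3\Big). \]
Comparing with \eqref{eq:lower}, the terms in $c$ cancel. Let $\eta\to0$ and use \eqref{eq:L3}. \qed

\section{Cartan curves and their correspondences}\label{sec:Cartan}

Let $B$ be the quaternion algebra of discriminant $D$, with a maximal order $\OO_B$, and let $G$ be the adjoint group of $B^\times$. Let $U=\prod U_\ell$, where $U_q=G(\Q_q)$ for $q\mid D$, the group $U_p\subset\PGL_2(\Z_p)$ is the preimage of $T_p$ for $p\mid N$, and $U_\ell=\PGL_2(\Z_\ell)$ otherwise. Then $X=X^D(T)$ is the compactified canonical model of level $U$. It is geometrically connected. We fix a finite map to $\PP^1$ from the curve with $N=1$, and let $\varphi$ be the induced map on $X$.

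Let $K\subset\C$ be an imaginary quadratic field with $\OO_K^\times=\{\pm1\}$, in which all $q\mid D$ split and all $p\mid N$ are unramified. Let $Y$ be the compactified coarse moduli space of triples $(E,C,\iota)$, where $E$ is an elliptic curve, $C$ is a cyclic subgroup of order $D$, and $\iota\colon\OO_K/N\hookrightarrow\End(E_N)$ is a ring embedding. On $Y$ we take $\varphi=j$. At $p\mid N$ the curve $Y$ has Cartan level structure, split or not according to the behaviour of $p$ in $K$. This type need not be that of $T_p$.

Let $k$ be the number of primes dividing $N$. The normalizers of the Cartan subgroups give actions over $\Q$ of $W:=(\Z/2\Z)^k$ on $X$ and $Y$ that preserve $\varphi$. On $Y$, the generator at $p$ composes the $p$-part of $\iota$ with complex conjugation. Let $w\in W$ be the product of the generators.

\smallskip\noindent\textbf{Convention.} \emph{Until the end of \S\ref{ss:height}, the number $k\geq2$ is fixed and the least prime factor of $N$ is sufficiently large. The symbol $o(1)$ refers to this prime tending to infinity.} In particular $m_X\asymp m_Y\asymp N^2$, with constants depending only on $D$.
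\smallskip

Let $\calF$ be the set of newforms of weight $2$ on $\Gamma_0(DN^2)$ with $a_q=1$ for all $q\mid D$. For $n$ prime to $DN$, let $C_n$ denote the Hecke correspondence of cyclic $n$-isogenies on $X$ or $Y$.

\begin{prop}\label{prop:transfer}
Each $f\in\calF$ occurs exactly once among the differentials on $X$, and exactly once on $Y$. Let $e_f$ denote the corresponding symmetric idempotents, of trace $2$. There is a $W$-equivariant $u_f\in\Hom(J_X,J_Y)\otimes\R$ with $u_f^\dagger u_f=e_f$ and $u_fu_f^\dagger=e_f$. The element $w$ acts on the $f$-part by the Fricke eigenvalue of $f$.
\end{prop}

\begin{prop}\label{prop:corr}
For every $\eps>0$ there is an $n_0$, depending only on $\eps$, with the following property. Let $Z\subset X\times X$ be a $\Q$-irreducible curve whose two degrees lie between $1$ and $N$. Then the two degrees are equal, and one of the following holds:
\begin{enumerate}
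\item $Z=\gamma C_n$ with $\gamma\in W$ and $n\leq n_0$;
\item the eigenvalue of $u_Z$ on every $f\in\calF$ is at most $\eps\deg Z$ in absolute value.
\end{enumerate}
\end{prop}

\subsection{Proof of Proposition~\ref{prop:transfer}}
Let $\pi$ be the automorphic representation of $f$. For $p\mid N$, let $\sigma_p$ be the representation of $\PGL_2(\F_p)$ on the vectors of $\pi_p$ fixed by the principal congruence subgroup of level $p$. The preimage of a split Cartan subgroup is conjugate to $\Gamma_0(p^2)$. So $\sigma_p$ has a unique line fixed by a split Cartan subgroup, and the normalizer acts on it by the Atkin--Lehner eigenvalue. There is no Borel-fixed vector, so $\sigma_p$ contains neither the trivial nor the Steinberg representation.

The permutation representations attached to the two types of Cartan subgroup differ by copies of the Steinberg representation, and so do those attached to their normalizers \cite{dSE}. Hence a non-split Cartan subgroup also fixes a unique line, with the same sign. For $q\mid D$, the condition $a_q=1$ says that $\pi_q$ corresponds to the trivial representation of $G(\Q_q)$. The Jacquet--Langlands correspondence now shows that $f$ occurs once on each curve, with the same character of $W$. The Atkin--Lehner eigenvalues at the primes $q\mid D$ are $-1$, and their number is even. This gives the claim about $w$.

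By the Eichler--Shimura relation and Faltings' isogeny theorem, the factors of $J_X$ and $J_Y$ attached to the Galois orbit of $f$ are Hecke-equivariantly isogenous over $\Q$. Take for $u_f$ a suitable real multiple of the $f$-component of an isogeny. \qed

\subsection{Correspondences of small degree}

\begin{lemma}\label{lem:Hecke}
A curve $Z$ as in Proposition~\ref{prop:corr} is the Hecke correspondence attached to a double coset $UgU$.
\end{lemma}

\begin{proof}
Let $\ell$ be the least prime not dividing $DN$. Since $u_Z$ is defined over $\Q$, its reduction modulo $\ell$ commutes with Frobenius. By the Eichler--Shimura relation, $u_Z$ commutes with $C_\ell$. Hence, for all $x,x'\in X(\C)$, the effective divisors
\[ ZC_\ell(x)+C_\ell Z(x')\quad\text{and}\quad C_\ell Z(x)+ZC_\ell(x') \]
are linearly equivalent. Their degree is at most $2(\ell+1)N$, while the gonality of $X$ is $\gg N^2$ \cite{Abr}. So they are equal. As neither composite has fibral components, $ZC_\ell=C_\ell Z$.

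Write the non-cuspidal part of $X(\C)$ as $X^\circ=\Gamma\backslash\HH$. Call $x\in X^\circ$ \emph{good} for a correspondence if, near a preimage of $x$ in $\HH$, every branch of the correspondence lifts to a single-valued holomorphic map to $\HH$. All but finitely many points are good for $Z$. The branches of $C_\ell$ are automorphisms of $\HH$. Therefore $x$ is good for $C_\ell Z$ if and only if it is good for $Z$, and it is good for $ZC_\ell$ if and only if every point of $C_\ell(x)$ is good for $Z$. Since $C_\ell$ is symmetric, the finite set of points that are not good for $Z$ is stable under $C_\ell$. All $C_\ell$-orbits in $X^\circ$ are infinite, so this set is empty.

The same holds for the transpose of $Z$. Thus the normalization of a component of the preimage of $Z$ in $\HH\times\HH$ is an unramified covering of both factors, so it is the graph of an automorphism of $\HH$. This automorphism commensurates $\Gamma$, and hence lies in $G(\Q)$. The corresponding Hecke correspondence is $\Q$-irreducible and shares a component with $Z$, so it equals $Z$.
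\end{proof}

\begin{lemma}\label{lem:coeff}
Let $f\in\calF$ and $p\mid N$, and let $x\in\pi_p$ be a unit vector fixed by $U_p$. If $g\in\PGL_2(\Q_p)$ is not in the preimage in $\PGL_2(\Z_p)$ of the normalizer of $T_p$, then $|(gx,x)|\ll p^{-1/4}$.
\end{lemma}

\begin{proof}
Write $T=T_p$, and write $e_H$ for averaging over a subgroup $H$. By uniqueness, $x$ lies in an irreducible constituent $\sigma$ of $\sigma_p$. The quadratic character of $\PGL_2(\F_p)$ is nontrivial on $T$, so $\dim\sigma\geq p-1$.

Suppose that $g\notin\PGL_2(\Z_p)$. By the Cartan decomposition, $gx$ is fixed by a subgroup of $\PGL_2(\Z_p)$ whose reduction is a Sylow $p$-subgroup $H$. Hence $|(gx,x)|\leq\|e_Hx\|$. If $T$ normalizes $H$, then $e_Hx$ is Borel-fixed and vanishes. Otherwise $H$ has at least $p-1$ conjugates under $T$. By Schur's lemma, the sum of $\|e_{H'}x\|^2$ over all Sylow subgroups $H'$ is $(p+1)\dim\sigma^H/\dim\sigma\leq2$. So $\|e_Hx\|^2\leq2/(p-1)$.

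Now suppose that $g\in\PGL_2(\Z_p)$, and put $T'=gTg^{-1}\neq T$. If $T$ and $T'$ lie in a common Borel subgroup $B_0$, we may take $g\in B_0\setminus T$. This set is a single double coset of $T$, and $e_{B_0}x=0$, so $|(gx,x)|=1/(p-1)$.

In the remaining case, comparison with the regular representation gives
\[ |(gx,x)|^4=\tr_\sigma(e_Te_{T'})^2\ll p^{-2}\,\#\{t_1,t_2\in T,\ t_1',t_2'\in T': t_1t_1't_2t_2'=1\}. \]
Diagonalize $T$ over $\overline{\F}_p$. The product of the off-diagonal entries divided by the determinant is constant on double cosets of $T$. On $T'$ it is a nonconstant rational function of degree $2$, since $T'$ is not triangular. So each $t_1'$ allows at most two values of $t_2'$. These determine $t_1,t_2$ unless $t_1'$ normalizes $T$, which happens for at most two $t_1'$ and then leaves $\#T$ choices. The count is therefore $O(p)$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:corr}}
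By Lemma~\ref{lem:Hecke}, the eigenvalue of $u_Z/\deg Z$ on $f$ is a product of local matrix coefficients $(g_\ell x_\ell,x_\ell)$, each of absolute value at most $1$. Away from $DN$ the double coset is that of some $C_n$, and by the Ramanujan bound these places contribute $O(n^{-1/3})$. So (2) holds if $n>n_0(\eps)$. By Lemma~\ref{lem:coeff} it also holds unless $g_p$ lies in the preimage of the normalizer of $T_p$ for every $p\mid N$. What remains is case (1). \qed

\section{Heights on the auxiliary modular curve}\label{sec:CM}

Fix an ideal $\mathfrak d$ with $\OO_K/\mathfrak d\cong\Z/D\Z$. The triple $(\C/\OO_K,\mathfrak d^{-1}/\OO_K,\iota)$, with the natural $\iota$, is a Heegner point $y_0\in Y$ defined over the Hilbert class field of $K$. Let $y^+$ be the average of its conjugates over $K$, let $y^-$ be the complex conjugate of $y^+$, and put $\bar y=(y^++y^-)/2$. Let $\calF_0\subset\calF$ be the set of non-CM forms. Define
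\[ v_f:=e_f[\bar y],\qquad v:=\sum_{f\in\calF_0}v_f\ \in J_Y(\Q)\otimes\R. \]

\begin{theorem}\label{thm:anchor}
Fix $n_0$, and assume that every prime $\ell\leq n_0$ not dividing $D$ is inert in $K$. There are an absolute constant $\delta>0$ and a constant $0<c_1\leq1$, depending only on $K$ and $D$, such that:
\begin{enumerate}
\item $|v_f|^2\leq N^{-1-\delta}$ for all $f\in\calF$;
\item if $v_f\neq0$, then $v_f$ spans $e_f(J_Y(\Q)\otimes\R)$;
\item $c_1\log N\leq|v|^2\leq2\log N$;
\item $\pair{\gamma C_nv,v}\geq-o(\log N)$ for all $\gamma\in W$ and all $n\leq n_0$ prime to $D$.
\end{enumerate}
\end{theorem}

\begin{prop}\label{prop:kappa}
For $f\in\calF_0$ we have $\kappa(e_f)\ll(\log N)/m_Y$ on $Y$, with a constant depending only on $D$.
\end{prop}

It is essential that $c_1$ and the last constant do not depend on $k$.

\subsection{CM points are nearly orthogonal}
Write $(\ ,\ )$ for the inner product on divisors for which the geometric points are orthonormal. For $p\mid N$, the level structures at $p$ on a given curve form a homogeneous space of $\PGL_2(\F_p)$. In the associated permutation representation, consider the projector that kills the trivial and Steinberg constituents. It is a combination of Hecke correspondences preserving the fibres of $j$. Let $\nu$ be the product of these projectors over $p\mid N$. On $J_Y$, it is the orthogonal projector onto the forms of conductor divisible by $N^2$. The constituents killed at $p$ have dimension $O(p)$ in a space of dimension about $p^2$. So for $j(y)\neq0,1728,\infty$ we have
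\begin{equation}\label{eq:nu}
(y-\nu y,\,y-\nu y)=o(1).
\end{equation}

\begin{prop}\label{prop:orth}
Let $\calJ$ be a fixed finite set of $j$-invariants with CM by orders of $K$. The points of $j^{-1}(\calJ)$ have pairwise disjoint systems of discs, all of the same cost $(1+o(1))\log N$. Moreover, for $y,y'\in j^{-1}(\calJ)$,
\[ \pair{\nu[y],\nu[y']}=\big((y,y')+o(1)\big)\log N. \]
\end{prop}

\begin{proof}
\emph{Discs away from $N$.} Let $j_0\in\calJ$; note that $j_0\neq0,1728$. At archimedean places take a small fixed radius. Let $v$ be a finite place not dividing $N$. Over a small $v$-adic disc about $j_0$, a Weierstrass family with invariant $j$ has constant good reduction, so its $N$-torsion is constant. The fixed cover $X_0(D)\to\PP^1$ also splits over a small disc. Hence we may take radii that are independent of $N$, equal to $1$ for almost all $v$, and small enough to separate the points of $\calJ$.

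\emph{Discs at $p\mid N$.} Since $p$ is large, the points of $\calJ\cup\{0,1728\}$ are distinct modulo $v$, and the residue disc of $j_0$ is a universal deformation space. The level structure prime to $p$ splits over it. We claim that there is a radius $r_v=p^{-1+O(1/p)}$ with two properties: the Galois cover $X(p)\to\PP^1$ splits over the disc of radius $r_v$, and its local degree is divisible by $p$ along the open segment from the boundary point of this disc to the Gauss point.

If the reduction is ordinary, the cover is obtained by extracting a $p$-th root of the Serre--Tate parameter, and $r_v=p^{-p/(p-1)}$ works. If it is supersingular, let $u$ be a Lubin--Tate parameter. We have $|u(j_0)|\leq1/p$, because $p$ is unramified in $\Q(j_0)$. Take $r_v=p^{-p/(p+1)}$. For $|u|<r_v$, the Newton polygon of $[p](x)/x$ in the formal group has one finite slope, and after rescaling the equation reduces to $x^{p^2-1}=\text{constant}$. Hensel's lemma shows that the cover splits. For $r_v<|u|<1$ there is a root with $|x|^{p(p-1)}=|u|$. Since $\log|x|$ has integral slopes on the cover, the local degree is divisible by $p$. This proves the claim.

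Cartan subgroups have order prime to $p$, so the local degrees of $Y\to\PP^1$ along the segment are also divisible by $p$. The cost of our discs is $c=(1+o(1))\log N$.

\emph{Energies.} Choose two primes $p_1,p_2\mid N$, and let $\mu_i$ be the operator that averages over all level structures at $p_i$. Put $A_y=(1-\mu_1)(1-\mu_2)y$. We claim that
\begin{equation}\label{eq:smallenergy}
\sum_vn_vE_v(A_y)\ll1+\sum_{p\mid N}\frac{\log p}p=o(\log N).
\end{equation}
The absolute values of the coefficients of $A_y$ sum to at most $4$. At an archimedean place, replace each circle measure by a fixed smooth radial probability measure in the same disc. The difference has energy $O(1)$. The smoothed measure has a density of norm $O(1)$ in $L^2$ of the hyperbolic area. By Selberg's bound $\lambda_1\geq3/16$, its energy is $O(1)$ too.

Let $v$ be finite, and choose $i$ with $v\nmid p_i$. Let $Y'$ be the curve obtained by forgetting the level structure at $p_i$. Then $A_y$ is a combination, of total weight at most $2$, of differences $y_1-y_2$ of points with the same image in $Y'$. The curve $X(p_i)$ has good and irreducible reduction at $v$ \cite{KM}, so its decomposition group at the Gauss point is the simple group $\PSL_2(\F_{p_i})$. By Dickson's classification, this group is not a subquotient of the geometric monodromy group of $Y'\to\PP^1$. Hence each point of $Y'$ above the Gauss point has a single preimage in $Y$.

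Lift the segment from the boundary of the disc at $j(y)$ to the Gauss point, first to $Y'$ and then to $Y$, starting at the discs of $y_1$ and of $y_2$. The two lifts end at the same point. Each has length at most $\log(1/r_v)$, and at most $\log(1/r_v)/p$ if $v\mid p\mid N$. This bounds $E_v(y_1-y_2)$ and proves \eqref{eq:smallenergy}.

\emph{Conclusion.} We have $(y-A_y,y-A_y)=o(1)$. Lemma~\ref{lem:energy}, \eqref{eq:smallenergy} and the Cauchy--Schwarz inequality give $\pair{A_y,A_{y'}}=((y,y')+o(1))\log N$. Lemma~\ref{lem:energy} also gives $|A|^2\leq c\,(A,A)$ for every divisor $A$ of degree $0$ supported on $j^{-1}(\calJ)$. With \eqref{eq:nu}, this shows that $|A_y-\nu[y]|^2=o(\log N)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:anchor}}
The curve $Y$ is attached to an order of discriminant $DN^2$ that contains $\OO_K$. The Gross--Zagier formula, in the form of \cite[Theorem 1.5, Special case 1]{CST}, says that
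\[ |e_f[y^+]|^2=c_K\,L'(f/K,1)/(f,f), \]
where $c_K>0$ depends only on $K$ and $(f,f)=\int_{\Gamma_0(DN^2)\backslash\HH}|f|^2\,dx\,dy$. We have $(f,f)\geq N^{2-o(1)}$ \cite{HL}. The function $L(f/K,s)$ is a product of two $L$-functions of degree $2$ and conductor $O(N^2)$. By subconvexity \cite{MV}, each is $O(N^{1/2-\delta})$ within $1/\log N$ of the centre. Cauchy's formula now gives (1).

If $v_f\neq0$, then $L(f/K,s)$ has a simple zero at $1$, so $L(f,s)$ vanishes to order at most $1$. By Gross--Zagier and Kolyvagin--Logachev \cite{KL}, this order equals the dimension of $e_f(J_Y(\Q)\otimes\R)$. So both equal $1$, which proves (2). It also shows that $f$ has Fricke eigenvalue $+1$. Hence $wv=v$.

To prove (3) and (4), we first discard the CM forms. They occur only if $D=1$, and they come from Hecke characters of fields of discriminant $-N_1$ with $N_1\mid N$. Such a character has conductor of norm $N^2/N_1$ and prescribed restriction to $\Z$. So there are at most $N^{1+o(1)}$ CM forms, and by (1) their contribution is $o(1)$.

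Next we describe the condition at $q\mid D$. The points linked to a given point by $q$-power isogenies are parametrized by the oriented edges of the Bruhat--Tits tree at $q$. Let $H_i$ be the Hecke operator sending an edge $e$ to $\sum\pm e'$, where $e'$ runs over the oriented edges whose midpoint is at distance $i$ from that of $e$. The sign is $+$ if $e$ and $e'$ point the same way along a geodesic through both. By the Ramanujan bound, $H_i$ has norm $O((i+1)q^{i/2})$ on cusp forms. So
\[ P_q:=\frac{q-1}{2(q+1)}\sum_{i\geq0}q^{-i}H_i \]
converges in operator norm, uniformly in $N$. Its kernel is symmetric, and is a harmonic $1$-cochain in each variable. Thus $P_q$ is self-adjoint and takes values in the $q$-new forms with $a_q=1$. On those forms $H_0=2$ and $H_i=4$ for $i\geq1$, so $P_q$ is the orthogonal projector onto them. Hence $\sum_{f\in\calF}e_f=\nu\prod_qP_q$.

Let $P^{(R)}$ be the product of the series truncated at $i\leq R$. For fixed $R$, the divisors $\gamma C_nP^{(R)}\bar y$ lie over a fixed finite set $\calJ$. Proposition~\ref{prop:orth} gives $|v|^2\leq2\log N$ and
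\begin{equation}\label{eq:coincidences}
\pair{\gamma C_nv,v}=\big((\gamma C_nP^{(R)}\bar y,\bar y)+\eps_R+o(1)\big)\log N,
\end{equation}
where $\eps_R\to0$ as $R\to\infty$, uniformly in $N$. It remains to compute the inner product of divisors.

If $n>1$, the primes dividing $n$ are inert, so the points of $\gamma C_nP^{(R)}\bar y$ have conductor divisible by $n$. The inner product is $0$.

Let $n=1$. At the points of $P^{(R)}y^+$, the embedding $\iota$ is the normalized action of $\OO_K$ at every $p\mid N$. At the points of $P^{(R)}y^-$, it is the conjugate action at every $p\mid N$. So the inner product is $0$ unless $\gamma\in\{1,w\}$, and in that case $\gamma v=v$. This proves (4).

Finally, $(P^{(R)}\bar y,\bar y)=\frac12(P^{(R)}y^+,y^+)$. An edge can lead from a point of $y^+$ to a point of $y^+$ only if it has the form $\Lambda\subset\mathfrak q^{-1}\Lambda$, where $\Lambda$ is $\OO_K$-stable and $\mathfrak q\mid\mathfrak d$. These edges lie on one geodesic and all point the same way. So every contribution is positive, and the trivial one gives
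\[ (P^{(R)}\bar y,\bar y)\geq\frac1{2h_K}\prod_{q\mid D}\frac{q-1}{2(q+1)}, \]
where $h_K$ is the class number. By \eqref{eq:coincidences}, (3) holds with $c_1$ equal to half of this number. \qed

\subsection{Proof of Proposition~\ref{prop:kappa}}
We compute $\xi_Y\cdot\Theta_{e_f}$ using the divisor $j^*(\infty)$. By the Manin--Drinfeld theorem, $\Theta_{e_f}$ vanishes at the cusps. At each finite place, Tate uniformization shows that the locus $|j|>1$ is a union of open discs, so it carries no curvature. Therefore
\[ m_Y\kappa(e_f)=2\int_{Y(\C)}\log^+|j|\,|\omega_f|^2\Big/\int_{Y(\C)}|\omega_f|^2, \]
where $\omega_f$ is the differential attached to $f$. Let $E(\tau,\sigma)$ be the real analytic Eisenstein series of level $1$, and put $I(\sigma)=\int E(\cdot,\sigma)|\omega_f|^2$ and $\eta=1/\log N$. We have $\log^+|j|\ll E(\cdot,1+\eta)$, and the residue of $E$ at $1$ is constant. So it suffices to prove
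\begin{equation}\label{eq:RS}
I(1+\eta)\ll\eta^{-1}\operatorname{Res}_{\sigma=1}I(\sigma).
\end{equation}

The automorphic form attached to $\omega_f$ is a pure tensor. Rankin--Selberg unfolding gives, up to a constant factor,
\[ I(\sigma)=\frac{\Gamma(\sigma+1)}{(4\pi)^\sigma}\,\frac{\zeta^{DN}(\sigma)L^{DN}(\sigma,\Sym^2f)}{\zeta^{DN}(2\sigma)}\prod_{\ell\mid DN}I_\ell(\sigma),\qquad I_\ell(\sigma)=\sum_{i}b_{\ell,i}\,\ell^{-i\sigma}. \]
Here the superscript means that the Euler factors at $\ell\mid DN$ are omitted. The number $b_{\ell,i}\geq0$ is a multiple of the mean square of the local Whittaker function on $\operatorname{diag}(\ell^i,1)\PGL_2(\Z_\ell)$. That function is invariant under the principal congruence subgroup of level $\ell$, so $b_{\ell,i}=0$ for $i<-1$. Hence
\[ \prod_\ell I_\ell(1+\eta)\leq(DN)^\eta\prod_\ell I_\ell(1)\ll\prod_\ell I_\ell(1). \]
The product of the omitted Euler factors changes by a bounded factor between $1$ and $1+\eta$.

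Since $f$ is not CM, $L(\sigma,\Sym^2f)$ has no zero within $c\eta$ of $1$, for some $c>0$ depending only on $D$ (\cite[Appendix]{HL}, \cite[\S5.12]{IK}). Compare the partial fraction expansion of $L'/L$ at $\sigma\in[1,1+\eta]$ with that at $1+\eta$, where the Euler product gives $L'/L\ll\log N$. This shows that $L'/L\ll\log N$ on the whole interval. Thus $L(1+\eta,\Sym^2f)\ll L(1,\Sym^2f)$, and \eqref{eq:RS} follows. \qed

\section{Uniform bounds}\label{sec:main}

We first prove the following height bound, and then deduce the results of the introduction.

\begin{theorem}\label{thm:height}
There is an absolute constant $A$ with the following property. For all $d$ and $D$ there are integers $k$ and $p_0$ such that, if $N$ is a product of $k$ distinct primes greater than $p_0$, then every point $P$ of degree at most $d$ on $X^D(T)$ satisfies $h(P)\leq N^A$.
\end{theorem}

\subsection{Proof of Theorem~\ref{thm:height}}\label{ss:height}
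Write $m=m_X$ and $\lambda=\log N$. Suppose that $H:=h(P)>N^A$, with $A$ large. Then $\varphi(P)\notin\Sigma$, so $W$ acts freely on the orbit of $P$. By Lemma~\ref{lem:poly}(1), the conjugates of $P$ and their translates under $W$ have systems of discs of cost at most $C_0H$, where $C_0\geq2$ depends only on $D$.

The constants are chosen in the following order. Put $\eps=1/((3+C_0)d)$, and take $n_0$ from Proposition~\ref{prop:corr}. Choose $K$ in which the primes dividing $D$ split and all other primes up to $n_0$ are inert, and take $c_1$ from Theorem~\ref{thm:anchor}. Put
\[ \theta=\frac{1}{5+C_0}\sqrt{\frac{c_1}{2d}}. \]
By Proposition~\ref{prop:kappa} there is a $C_1$, depending only on $D$, with $\kappa(e_f)\leq C_1\lambda/m$ on $Y$ for all $f\in\calF_0$. Choose $k\geq2$ with
\begin{equation}\label{eq:k}
2^k>C_1\theta^{-4}+1.
\end{equation}
Finally, take $p_0$ sufficiently large. The exponents in the terms $N^{O(1)}$ below are absolute.

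Let $P_1,\dots,P_{d'}$ be the conjugates of $P$, and let $z\in J_X(\Q)\otimes\R$ be the average of the $[P_i]$. We must first exclude the possibility that the conjugates cancel in the eigenspaces where $v$ is concentrated. Put
\[ s:=\sum_{f\in\calF_0}|v_f|^2e_f\in\End(J_X)\otimes\R. \]
Then $\tr s=2|v|^2$ and $\|s\|^2\leq2|v|^2N^{-1-\delta}$.

\smallskip\noindent\emph{Step 1: the class of $\eps|v|^2(\xi_1+\xi_2)+\Pi_s$ on $X\times X$ is nef.} Here $\xi_1,\xi_2$ are the two pullbacks of $\xi_X$. Let $Z$ be a $\Q$-irreducible curve with degrees $d_1,d_2\geq1$. We need
\[ \tr(su_Z)\geq-\eps|v|^2(d_1+d_2). \]
The genus of $X$ is $O(N^2)$. So if $\max(d_1,d_2)>N$, then Lemma~\ref{lem:nef} gives $\|u_Z\|^2\ll N(d_1+d_2)^2$, and $\|s\|\|u_Z\|=o(d_1+d_2)$. Otherwise Proposition~\ref{prop:corr} applies. In case (2) of that proposition the inequality is immediate. In case (1), Proposition~\ref{prop:transfer} gives $\tr(su_Z)=2\pair{\gamma C_nv,v}$, and Theorem~\ref{thm:anchor}(3) and (4) apply.

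\smallskip\noindent\emph{Step 2: we have}
\begin{equation}\label{eq:flat}
\pair{sz,z}\geq\frac{|v|^2H}{dm}.
\end{equation}
Apply Theorem~\ref{thm:ineq} on $X\times X$ to the single point $(P_i,P_j)$, with
\[ t=-s,\qquad\alpha=\beta=\eps|v|^2/m,\qquad a=b=\eps|v|^2+\alpha. \]
Its hypothesis holds by Step 1. With Lemma~\ref{lem:poly}(2), we get
\[ -\pair{s[P_i],[P_j]}\leq(3+C_0)\eps|v|^2H/m+N^{O(1)}=|v|^2H/(dm)+N^{O(1)}. \]
For $i=j$, Lemma~\ref{lem:poly}(3) gives $\pair{s[P_i],[P_i]}\geq2|v|^2H/m-N^{O(1)}\sqrt H$. Summing over $i$ and $j$,
\[ d'^2\pair{sz,z}\geq d'\Big(2-\frac{d'-1}d\Big)\frac{|v|^2H}m-N^{O(1)}\sqrt H. \]
Since $d'\leq d$ and $H>N^A$, this gives \eqref{eq:flat}.

\smallskip\noindent\emph{Step 3: turning $P$ towards a Heegner point.} If $v_f\neq0$, then $u_fz$ is a multiple of $v_f$ by Theorem~\ref{thm:anchor}(2). Hence
\[ \sum_{f\in\calF_0}\pair{u_fz,v_f}^2=\sum_{f\in\calF_0}|e_fz|^2|v_f|^2=\pair{sz,z}. \]
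Let $t=\sum_{f\in\calF_0}t_fu_f$, where $(t_f)$ is the positive multiple of $(\pair{u_fz,v_f})$ for which $\|t\|^2=2\sum t_f^2=m$. Then
\[ \pair{tz,[\bar y]}=\sqrt{m\pair{sz,z}/2}\geq(5+C_0)\theta\sqrt{H\lambda},\qquad\kappa(tt^\dagger)=\sum t_f^2\kappa(e_f)\leq C_1\lambda/2. \]
The number $\pair{tz,[\bar y]}$ is the average of $\pair{t[P_i],[y]}$ over the conjugates $P_i$ of $P$ and $y$ of $y_0$. So we may assume that $\pair{t[P],[y]}\geq(5+C_0)\theta\sqrt{H\lambda}$ for one such $y$. As $t$ is $W$-equivariant, the same inequality holds for all the pairs $(\gamma P,\gamma y)$ with $\gamma\in W$.

\smallskip\noindent\emph{Step 4: the contradiction.} Put $u=\sqrt{H/\lambda}$. Apply Theorem~\ref{thm:ineq} on $X\times Y$ to these $r=2^k$ pairs, with
\[ a=2\theta m/u,\qquad b=2u/\theta,\qquad\alpha=\theta/u,\qquad\beta=\theta u. \]
We have $a-r\alpha\geq\theta m/u$ and $b-\beta\geq u/\theta$. The product of these lower bounds is $\|t\|^2$, and $u^2\geq8g_Ym$ because $A$ is large. So the hypothesis holds by Lemma~\ref{lem:nef}.

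The height $h(y)$ is independent of $N$, and $c(\gamma y)\leq2\lambda$ by Proposition~\ref{prop:orth}. In each summand, the three subtracted terms are therefore at most $3\theta\sqrt{H\lambda}$, $\theta\sqrt{H\lambda}$ and $C_0\theta\sqrt{H\lambda}$. Using Lemma~\ref{lem:poly}(2) on the right side, we obtain
\[ 2^k\theta\sqrt{H\lambda}\leq C_1\theta^{-3}\sqrt{H\lambda}+N^{O(1)}. \]
Since $H>N^A$, this contradicts \eqref{eq:k}. \qed

\subsection{Proof of Theorem~\ref{thm:points}}
Here implied constants depend on $d$ and $D$. Let $P$ be a point of degree at most $d$ that is neither a cusp nor CM. Lifting it to a fixed fine moduli curve, we obtain an abelian surface $\mathcal A$ with $\End\mathcal A=\End\overline{\mathcal A}=\OO_B$ over a field $F\supset\Q(P)$ of degree $O(1)$. We may assume that $\mathcal A$ is semistable. Its Faltings height is $O(h(P)+1)$.

For $p\mid N$ we have $\mathcal A_p\cong V\oplus V$, where $\Gamma_F$ acts on the plane $V$ through a Cartan subgroup. So $\End_{\Gamma_F}(\mathcal A_p)$ has dimension at least $8$, while $\End\mathcal A$ has rank $4$. Masser and W\"ustholz \cite{MW} prove that there is a positive integer, bounded polynomially in $[F:\Q]$ and the Faltings height, that kills the cokernel of $\End\mathcal A\to\End_{\Gamma_F}(\mathcal A_n)$ for every $n$. This integer is divisible by $N$. Hence $N\ll(h(P)+1)^{A'}$ for an absolute constant $A'$.

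Take $k$ and $p_0$ from Theorem~\ref{thm:height}. We may assume that $N$ has at least $k$ prime factors greater than $p_0$. Let $p_1<\dots<p_k$ be the smallest of them. Applying Theorem~\ref{thm:height} to the image of $P$ at level $p_1\cdots p_k$ gives $h(P)\leq p_k^{kA}$. Thus $N\ll p_k^{kAA'}$, and $N$ has at most $kAA'+O(1)$ prime factors greater than $p_k$. It has at most $p_0+k$ others. \qed

\subsection{Proof of Theorem~\ref{thm:EC}}
Let $p\geq5$ divide $n$. The image of $\Gamma_F$ in $\operatorname{GL}_2(\F_p)$ is abelian, so its image in $\PGL_2(\F_p)$ lies in a Cartan subgroup or is a $p$-group. In the second case the determinant is always a square. Since the determinant is the cyclotomic character, $F$ then contains the quadratic subfield of $\Q(\zeta_p)$. This happens for at most $\log_2d$ primes.

Let $N$ be the product of the remaining primes $p\geq5$ dividing $n$. Then $E$ gives a non-cuspidal, non-CM $F$-point on a curve $X^1(T)$ of level $N$, and Theorem~\ref{thm:points} applies. \qed

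\subsection{Proof of Theorem~\ref{thm:Br}}
Suppose first that $S$ is a principal homogeneous space of an abelian surface $\mathcal A$. Translations act trivially on cohomology, so $\Br\Sbar\cong\Br\overline{\mathcal A}$ as Galois modules. This module is isomorphic to the geometric Brauer group of the Kummer surface of $\mathcal A$ \cite{SZ12}, which has Picard rank $19$ and discriminant $\pm8\Delta$. So we may assume that $S$ is a K3 surface. We may also replace $F$ by extensions of degree bounded in terms of $\Delta$.

Embed $F$ in $\C$, and let $\Lambda$ be the transcendental lattice of $S$. It has signature $(2,1)$ and discriminant $\pm\Delta$, so there are finitely many possibilities for it. The even Clifford algebra of $\Lambda_\Q$ is an indefinite quaternion algebra $B$ of discriminant $D\mid2\Delta$, and $\SO(\Lambda_\Q)=G$. For $p\nmid6\Delta$ we identify $\SO(\Lambda\otimes\Z_p)$ with $\PGL_2(\Z_p)$. Then $\Lambda/p$ is the adjoint representation of $\PGL_2(\F_p)$.

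After a bounded extension, $\Gamma_F$ acts trivially on $\NS\Sbar$, and it acts on $\Lambda\otimes\widehat\Z\subset H^2(\Sbar,\widehat\Z(1))$ through a homomorphism $\rho$ to the image of $\widehat\OO_B^\times$. The period map of polarized K3 surfaces to the orthogonal Shimura variety is defined over $\Q$ and is compatible with \'etale cohomology \cite{Riz,MP}. The Shimura curve of $G$ embeds in that Shimura variety over $\Q$. Consequently $S$ defines a point of this curve at infinite level, on which $\Gamma_F$ acts through $\rho$. The point is not CM, because a CM point would give a transcendental lattice of rank $2$.

Let $p\nmid6\Delta$ divide $\#(\Br\Sbar)^{\Gamma_F}$. The Kummer sequence gives $(\Br\Sbar)[p]\cong\Lambda/p$, so $\rho$ fixes a nonzero vector of the adjoint representation modulo $p$. The stabilizer of such a vector is a Cartan subgroup or a $p$-group. By the reciprocity law on connected components, the reduced norm of $\rho$ is the cyclotomic character modulo squares. So, as in the proof of Theorem~\ref{thm:EC}, the second case occurs for at most $\log_2[F:\Q]$ primes. If $N$ is the product of the other primes, we obtain a non-cuspidal, non-CM $F$-point on a curve $X^D(T)$ of level $N$. Theorem~\ref{thm:points} completes the proof. \qed

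\end{document}
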